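\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\out}{\mathrm{out}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{{\bf\large On Optimal Random Selection under Adaptive Corruptions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\small{\bf Abstract.} In this paper we determine how well $n$ parties can select one of $q$ outcomes by
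public discussion when an adversary may adaptively corrupt $k$ of them. We show that, for the best protocol,
the largest probability with which an outcome can be forced is
$1-\exp\{-(1+o(1))k^2/(2(q-1)n)\}$, provided that $\sqrt n\ll k\ll n/\log(2+q/n)$. The number of rounds and
the length of the messages are unrestricted. The threshold for forcing an outcome is therefore of order
$\sqrt{nq}$, and below the threshold the optimal loss of min-entropy is $\log_2(k^2/2n)+o(1)$ bits. We derive
an attack on arbitrary protocols from a fixed point that couples $q$ adversaries, one for each outcome, and we
match it with two explicit protocols: the veto rule, and a protocol in which the parties cut random arcs out of
a circle.}
\end{quote}

\section{Introduction}
A basic task in distributed computing is to make a common random choice when some participants cheat. In the
full-information model of Ben-Or and Linial~(1985) all messages are broadcast and the adversary is
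computationally unbounded. The adversary is called \emph{static} if it chooses the corrupted parties in advance,
and \emph{adaptive} if it chooses them while the protocol runs. For the choice of a single bit, Ben-Or and Linial
conjectured that no $n$-party protocol withstands more than the $O(\sqrt n)$ adaptive corruptions tolerated by
majority voting. Special cases were proved by Lichtenstein {\em et al.}~(1989), Goldwasser {\em et al.}~(2015)
and Kalai {\em et al.}~(2018), and Haitner and Karidi-Heller~(2020) established the conjecture for all protocols
up to polylogarithmic factors.

The choice of one out of many outcomes, such as a random string or the winner of a lottery, is known as
\emph{random selection}. For static adversaries it has been studied by, among others, Goldreich {\em et
al.}~(1998), Gradwohl {\em et al.}~(2006), Filmus {\em et al.}~(2019) and Chattopadhyay {\em et al.}~(2025). To
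our knowledge, for adaptive adversaries even the order of magnitude of the number of corruptions needed to force
one of $q$ outcomes has remained undetermined. In this paper we show that it is $\sqrt{nq}$ for $q\le n$, and we
identify the optimal forcing probability asymptotically, including the constant, below, at and above this
threshold.
\smallskip

\noindent{\bf Selection protocols.} We write $[n]=\{1,\ldots,n\}$. As in Haitner and Karidi-Heller~(2020), one
party speaks at a time, and the law of an honest message is determined by the preceding messages.

\begin{definition}\label{def:protocol}
{\bf (i)} A {\em protocol} with $n$ parties and $q$ outcomes is a finite rooted tree $\mathcal T$ with the
following data. Each internal node $h$ has a {\em speaker} $i(h)\in[n]$ and a strictly positive probability
vector $p(\cdot|h)$ on its set $\ch(h)$ of children. Each leaf $z$ has an {\em outcome} $\out(z)\in[q]$.

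\noindent{\bf (ii)} An execution starts at the root $o$. At each internal node $h$ a {\em $k$-adversary}, which
sees the execution and may randomise, can first corrupt further parties, up to a total of $k$. If $i(h)$ is
corrupted, the adversary then chooses the next node in $\ch(h)$. Otherwise the next node is drawn from
$p(\cdot|h)$ with fresh randomness.
\end{definition}

\noindent A party may thus speak any number of times, in an order that depends on the messages. We measure the
quality of a protocol by the largest probability that the adversary can give to a single outcome.

\begin{definition}
The {\em optimal forcing probability} is
$$V(n,k,q):=\inf_{\Pi}\ \max_{j\in[q]}\ \sup_{\mathcal A}\ \PP_{\Pi,\mathcal A}(\out=j),$$
where $\Pi$ ranges over the protocols with $n$ parties and $q$ outcomes, and $\mathcal A$ over the
$k$-adversaries.
\end{definition}

\noindent Equivalently, $-\log_2V$ is the supremum of the min-entropies that can be guaranteed for the outcome.
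Requiring the honest outcome to be uniform does not change $V$, since party~1 may begin by announcing a random
relabelling of $[q]$.
\smallskip

\noindent{\bf Main result.} The optimal forcing probability is governed by the quantity
$$\Lambda=\Lambda(n,k,q):=\frac{k^2}{2(q-1)n}.$$

\begin{theorem}\label{main}
Let $n\to\infty$, and let $k$ and $q\ge2$ vary with $n$ in such a way that
\begin{equation}\label{range}
\frac{k^2}{n}\to\infty\qquad\text{and}\qquad \frac kn\,\log\Big(2+\frac qn\Big)\to0 .
\end{equation}
Then
\begin{equation}\label{law}
V(n,k,q)=1-\exp\{-(1+o(1))\Lambda\}.
\end{equation}
This value is attained by protocols in which each party speaks once.
\end{theorem}

\begin{remark}
{\bf (i)} There is no assumption on the size of $\Lambda$. For $\Lambda\to0$, \eqref{law} says that
$V\sim k^2/(2nq)$. For $\Lambda\to\infty$ it gives the exact exponent of the probability that the adversary fails.

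\noindent{\bf (ii)} Some upper bound on $q$ is needed, as already a static adversary achieves $q^{-(1-k/n)}$ (see
Goldreich {\em et al.}~(1998)). At the two ends of the range \eqref{range}, where $k=O(\sqrt n)$ or where
$k\log(2+q/n)$ is of order $n$, we determine $V$ only up to constant factors (Theorem~\ref{thm:all}).

\noindent{\bf (iii)} Our attack uses Brouwer's theorem, and we do not claim that it is computationally efficient.
\end{remark}

\begin{remark}[Relation to coin flipping]
An attack on coins forces \emph{some} value, which is dictated by the protocol. It is tempting to force one of
$q$ outcomes by applying such an attack to each of the $\log_2q$ bits in turn, but a later attack may undo an
earlier one. Filmus {\em et al.}~(2019) point out this obstacle in the static setting. Theorem~\ref{main} shows
that in the adaptive setting no such reduction is possible, because the cost grows like $\sqrt q$ and not like a
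power of $\log q$. The special case $q=2$ of our attack also has the exponentially small failure probability
asked for by Haitner and Karidi-Heller~(2020).
\end{remark}

\begin{remark}[Relation to strongly adaptive corruptions]
The \emph{strongly} adaptive adversary of Goldwasser {\em et al.}~(2015) may corrupt a party after seeing its
message. If each party speaks once, such an adversary can force the most likely outcome with probability $0.99$
using $O(\sqrt{n\log q})$ corruptions; see Etesami {\em et al.}~(2020), and see Efron~(2026) for a multi-round
attack in the context of Byzantine agreement. The two models have the same threshold for coins, up to logarithms,
but by Theorem~\ref{main} they differ exponentially in their dependence on $q$.
\end{remark}

\noindent{\bf Contents.} In Section~\ref{sec:attack} we construct an attack on an arbitrary protocol
(Theorem~\ref{thm:attack}). In Section~\ref{sec:prot} we analyse the veto protocol, which is optimal when
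$\Lambda\to\infty$, and the circle protocol, which is optimal when $\Lambda$ is bounded. In
Section~\ref{sec:opt} we combine these results to prove Theorem~\ref{main}, derive bounds for all values of the
parameters, and give examples.

\section{A general attack}\label{sec:attack}
The lower bound on $V$ comes from the following non-asymptotic result.

\begin{theorem}\label{thm:attack}
Let $q\ge2$, $H>0$ and $k\ge m:=\sqrt{2(q-1)nH}+qH$. For any protocol with $n$ parties and $q$ outcomes there
exist $j\in[q]$ and a $k$-adversary such that
\begin{equation}\label{attack}
\PP(\out\ne j)\le\Big(1-\frac1q\Big)e^{-H}+\exp\Big\{-\frac{(k-m)^2}{2k}\Big\}.
\end{equation}
\end{theorem}

From Haitner and Karidi-Heller~(2020) we take the idea of corrupting parties at random, at a rate that reflects
their influence, and of altering their messages only gently. We design $q$ such adversaries simultaneously, one for
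each outcome. For each party we record the $q$ posterior probabilities that it is behaving honestly, and we keep
the vector of their reciprocals on a level set of a concave function $N$. The rate of new corruptions is then a
Jensen gap of $N$. We bound this gap by the affinity of Matusita~(1967) between the $q$ laws of the next message.
The clock $\tau$ below is the corresponding logarithmic form of the Hellinger process (see Chapter~IV in Jacod and
Shiryaev~(2003)).

Products, quotients and inequalities of vectors are understood coordinatewise, and $\one=(1,\ldots,1)$. We put
$\theta:=q\sqrt{2H/((q-1)n)}$, so that
\begin{equation}\label{theta}
n\,\frac{\theta(q-1)}{2q}+q\Big(1+\frac1\theta\Big)H=m,
\end{equation}
and for $a\in[0,\infty)^q$ we define
$$G(a):=\prod_{j=1}^qa_j^{1/q},\qquad
F(a):=\frac1\theta\Big(q(1+\theta)^{1/q}G(a)-\sum_{j=1}^qa_j\Big),\qquad
N(a):=\max_{0\le b\le a}F(b).$$
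We call $a\in(0,\infty)^q$ \emph{normalised} if $N(a)=F(a)=1$.

\begin{proof}[Proof of Theorem~\ref{thm:attack}]
We use three lemmas, which are proved at the end of the section. The first collects the properties of $N$.

\begin{lemma}\label{lem:N}
{\bf (i)} On $(0,\infty)^q$ the function $N$ is concave, positively homogeneous and continuous, and
$0<N(a)\le\min_ja_j$. Moreover, $N(\one)=F(\one)\ge1-\theta(q-1)/(2q)$.

\noindent{\bf (ii)} For $a\in(0,\infty)^q$ the maximum defining $N(a)$ is attained at a unique point $a^\flat$.
This point lies in $(0,\infty)^q$ and depends continuously on $a$. If $N(a)=1$, then $a^\flat$ is normalised and
$\one\le a^\flat\le a$.

\noindent{\bf (iii)} Let $a$ be normalised, let $r_1,\ldots,r_q$ be strictly positive probability vectors on a
finite set, and write $r(g)=(r_1(g),\ldots,r_q(g))$. Then
$$0\le1-\sum_gN(a\,r(g))\le q\Big(1+\frac1\theta\Big)\Big(1-\sum_gG(r(g))\Big).$$
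\end{lemma}

Let $\Delta$ be the set of probability vectors on $[q]$ whose entries are all at least $e^{-qH}/q$. To a family
$\pi=(\pi(h))_{h\in\mathcal T}\in\Delta^{\mathcal T}$ we associate normalised vectors $a^i(h)$, $i\in[n]$, and
numbers $\tau(h)$ by recursion from the root. We start with $a^i(o):=\one/N(\one)$ and $\tau(o):=0$. For an
internal node $h$ with speaker $i$ and for $g\in\ch(h)$ we set
\begin{gather}
v(g):=a^i(h)\frac{\pi(g)}{\pi(h)},\qquad b(g):=\frac{v(g)}{N(v(g))},\qquad
a^i(g):=b(g)^\flat,\qquad a^l(g):=a^l(h)\ \ (l\ne i),\label{rec1}\\
\kappa(h):=\Big(\sum_{g\in\ch(h)}\frac{p(g|h)}{N(v(g))}\Big)^{-1},\qquad
w(g):=\frac{\kappa(h)p(g|h)}{N(v(g))},\qquad r(g):=w(g)\frac{\pi(g)}{\pi(h)},\label{rec2}\\
\rho(h):=\sum_{g\in\ch(h)}w(g)\frac{G(\pi(g))}{G(\pi(h))},\qquad \tau(g):=\tau(h)-\log\rho(h).\label{rec3}
\end{gather}
Thus $w$ is a probability vector on $\ch(h)$, and
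\begin{equation}\label{key}
a^i(h)\,r(g)=w(g)v(g)=\kappa(h)\,p(g|h)\,b(g).
\end{equation}
The second lemma provides a family $\pi$ that is a martingale under $w$ and has suitable values at the leaves.

\begin{lemma}\label{lem:fix}
There exists $\pi\in\Delta^{\mathcal T}$ such that $0\le\tau<H$ on $\mathcal T$ and
\begin{align}
\pi(h)&=\sum_{g\in\ch(h)}w(g)\pi(g)&&\text{for every internal node $h$},\label{mart}\\
\pi_j(z)&=G(\pi(z))\,e^{\tau(z)-H}&&\text{for every leaf $z$ and every $j\ne\out(z)$}.\label{term}
\end{align}
\end{lemma}

We fix such a family. By \eqref{mart} each $r_j$ is a probability vector on $\ch(h)$. Let $W$ and $R_j$ be the laws
of the paths from the root with transition probabilities $w$ and $r_j$. Telescoping gives
$\pi_j(o)R_j(z)=W(z)\pi_j(z)$ for each leaf $z$, and by \eqref{rec3} the process $G(\pi)e^{\tau}$ is a
$W$-martingale. Hence \eqref{term} yields
$$\sum_{j=1}^q\pi_j(o)R_j(\out\ne j)=\sum_zW(z)\sum_{j\ne\out(z)}\pi_j(z)=(q-1)e^{-H}G(\pi(o)).$$
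As $G(\pi(o))\le1/q$, we can fix an outcome $j$ with
\begin{equation}\label{good}
R_j(\out\ne j)\le(1-1/q)e^{-H}.
\end{equation}
Next, \eqref{key} and $N(b(g))=1$ give $\sum_gN(a^i(h)r(g))=\kappa(h)$, while $\sum_gG(r(g))=\rho(h)$. By
Lemma~\ref{lem:N}(iii) and the inequality $1-\rho\le-\log\rho$ we obtain
\begin{equation}\label{hazard}
0\le1-\kappa(h)\le q\Big(1+\frac1\theta\Big)(\tau(g)-\tau(h)),\qquad g\in\ch(h).
\end{equation}
This bound controls the cost of producing the law $R_j$.

\begin{lemma}\label{lem:adv}
There is an adversary with unrestricted budget under which the execution has law $R_j$, and whose number $K$ of
corruptions satisfies $\EE[e^{uK}]\le\exp\{m(e^u-1)\}$ for all $u\ge0$.
\end{lemma}

Take $e^u=k/m$ and write $x=1-m/k$. By Markov's inequality,
$$\PP(K>k)\le\exp\{k(x+\log(1-x))\}\le e^{-kx^2/2}.$$
The $k$-adversary that follows the adversary of Lemma~\ref{lem:adv} until a $(k+1)$th corruption is required agrees
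with it on $\{K\le k\}$. Together with \eqref{good} this proves \eqref{attack}.
\end{proof}

\subsubsection*{Proofs of Lemmas~\ref{lem:N}, \ref{lem:fix} and \ref{lem:adv}}

\begin{proof}[Proof of Lemma~\ref{lem:N}]
{\bf (i)} The functions $G$ and $F$ are concave and positively homogeneous, hence so is $N$. In particular $N$ is
continuous on $(0,\infty)^q$. The arithmetic-geometric mean inequality, applied to the numbers $(1+\theta)b_j$ and
$b_l$, $l\ne j$, gives $F(b)\le b_j$, so that $N(a)\le\min_ja_j$. Applied to $b$ itself it gives
$F(b)\le F(\one)\sum_jb_j/q$, where
$$F(\one)=\frac q\theta\big((1+\theta)^{1/q}-1\big)>0.$$
Hence $N(\one)=F(\one)$ and $N(a)\ge F(\one)\min_ja_j>0$. The lower bound on $F(\one)$ follows from the Taylor
estimate $(1+\theta)^{1/q}\ge1+\theta/q-\theta^2(q-1)/(2q^2)$.

\noindent{\bf (ii)} A maximiser $b$ has $F(b)>0$ and therefore strictly positive entries. If $b$ and $b'$ are
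maximisers, then so is their midpoint, and thus $G(b+b')=G(b)+G(b')$. The equality case of the
arithmetic-geometric mean inequality for $b/(b+b')$ shows that $b$ and $b'$ are proportional, and $F(b)=F(b')>0$
then gives $b=b'$. If $a^{(l)}\to a$, any limit point $b$ of $(a^{(l)})^\flat$ satisfies $0\le b\le a$ and
$F(b)=\lim_lN(a^{(l)})=N(a)$. So $b=a^\flat$, which proves continuity. Finally,
$F(a^\flat)\le N(a^\flat)\le N(a)=F(a^\flat)$, and the last assertion follows from (i).

\noindent{\bf (iii)} The first inequality holds because $N$ is superadditive and $\sum_ga\,r(g)=a$. Put
$\Gamma:=q(1+\theta)^{1/q}G(a)/\theta$. As $N\ge F$ and $G$ is multiplicative,
$$1-\sum_gN(a\,r(g))\le F(a)-\sum_gF(a\,r(g))=\Gamma\Big(1-\sum_gG(r(g))\Big),$$
and the last bracket is non-negative by superadditivity of $G$. It remains to show that $\Gamma\le q(1+1/\theta)$.
Let $y_j:=a_j/((1+\theta)^{1/q}G(a))$, so that $\prod_jy_j=1/(1+\theta)$. Since $a$ maximises $F$ on $[0,a]$, we
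have $0\le\partial_jF(a)=(1/y_j-1)/\theta$, that is, $y_j\le1$. Consequently
$$1=F(a)=\frac\Gamma q\sum_j(1-y_j)\ge\frac\Gamma q\Big(1-\prod_jy_j\Big)=\frac\Gamma q\,\frac{\theta}{1+\theta},$$
as required.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fix}]
For $\pi\in\Delta^{\mathcal T}$ and a leaf $z$ let $s(z):=\min\{H,(H-\tau(z))^+\}$. We define $\Psi(\pi)$ at
internal nodes $h$ and at leaves $z$ by
$$\Psi(\pi)(h):=\sum_{g\in\ch(h)}w(g)\pi(g),\qquad
\Psi(\pi)_j(z):=\frac{\exp\{q\,s(z)I_{\{j=\out(z)\}}\}}{e^{qs(z)}+q-1}.$$
Then $\Psi$ maps the compact convex set $\Delta^{\mathcal T}$ into itself, and it is continuous by
Lemma~\ref{lem:N}(i),(ii) and \eqref{rec1}--\eqref{rec3}. By Brouwer's theorem it has a fixed point $\pi$. This
point satisfies \eqref{mart}, so that $\rho\le1$ by concavity of $G$. Hence $\tau$ is non-negative and
non-decreasing along paths.

Suppose that $\tau\ge H$ at some node. As $\tau$ takes the same value at all children of a node, there is then an
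internal node $h$ with $\tau(h)<H\le\tau(g)$ for all $g\in\ch(h)$. Every leaf $z$ below $h$ has $s(z)=0$, that is,
$\pi(z)=\one/q$. By \eqref{mart}, $\pi=\one/q$ at $h$ and at all its descendants. But then $\rho(h)=1$ and
$\tau(g)=\tau(h)$, a contradiction. Thus $\tau<H$ everywhere, and $s(z)=H-\tau(z)$. The definition of $\Psi$ gives
$G(\pi(z))=e^{s(z)}\pi_j(z)$ for $j\ne\out(z)$, which is \eqref{term}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:adv}]
The adversary privately labels each party \emph{active} or \emph{passive}, and corrupts a party when it first
becomes active. Initially the parties are active independently with probability $1-N(\one)$. At an internal node
$h$ with speaker $i$ we write $\alpha=a^i_j(h)\ge1$ and $\kappa=\kappa(h)\le1$. The adversary proceeds as follows.
\begin{itemize}
\item[(1)] If $i$ is passive, it is made active with probability $1-\kappa$.
\item[(2)] If $i$ is now passive, the next node $g$ is drawn from $p(\cdot|h)$. (The adversary performs this draw if
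$i$ was corrupted earlier.) If $i$ is active, $g$ is chosen with probability
$\kappa\,p(g|h)(b_j(g)-1)/(\alpha-\kappa)$.
\item[(3)] If $i$ is active, it is then made passive with probability
$(1/a^i_j(g)-1/b_j(g))/(1-1/b_j(g))$.
\end{itemize}
By Lemma~\ref{lem:N}(ii) we have $1\le a^i_j(g)\le b_j(g)$, and summing \eqref{key} over $g$ gives
$\kappa\sum_gp(g|h)b_j(g)=\alpha$. So (2) and (3) prescribe probabilities whenever their denominators are positive.
The computation below shows that, when a denominator vanishes, $i$ is active at that step with probability zero.

We claim that, conditionally on the execution reaching $h$, the labels before step (1) are independent and each party
$l$ is passive with probability $1/a^l_j(h)$. This is true at the root. If it is true at $h$, then $i$ is passive
after (1) with probability $\kappa/\alpha$. The probabilities of moving to $g$ with $i$ passive and with $i$ active
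are therefore
$$\frac{\kappa\,p(g|h)}{\alpha}\qquad\text{and}\qquad\frac{\kappa\,p(g|h)(b_j(g)-1)}{\alpha}.$$
By \eqref{key} their sum is $r_j(g)$. Given $g$, party $i$ is passive with probability $1/b_j(g)$ before (3), and
hence with probability $1/a^i_j(g)$ after (3). Steps (1)--(3) involve no other label, so the claim holds at $g$. By
induction it holds at all nodes, and the execution has law $R_j$.

The number $K$ is at most the number of successes among the $n$ initial trials and the trials in step (1). Given
everything that precedes it, an initial trial succeeds with probability $1-N(\one)$, and the trial at $h$ succeeds
with probability at most $1-\kappa(h)$. Along any path these bounds add up to at most $m$, by
Lemma~\ref{lem:N}(i), \eqref{hazard}, the inequality $\tau<H$ and \eqref{theta}. An indicator $I$ with conditional
mean at most $x$ satisfies $\EE[\exp\{uI-x(e^u-1)\}\mid\text{past}]\le1$. The product of these exponentials is thus a
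supermartingale, and the bound on $\EE[e^{uK}]$ follows.
\end{proof}

\section{Veto and circle protocols}\label{sec:prot}
We turn to upper bounds on $V$. In both protocols of this section the parties speak once, in the order
$1,\ldots,n$. A message can do much harm to a given outcome but can help it only slightly. We call a party
\emph{honest} if it is uncorrupted at the time it speaks.
\smallskip

\noindent{\bf The veto protocol.} Each party names a uniformly random element of $[q]$. The outcome is the element
named least often, with ties going to the smallest. This is the veto, or anti-plurality, rule of voting theory.

\begin{proposition}\label{prop:veto}
If $k/n\to0$ and $\Lambda\to\infty$, then $1-V(n,k,q)\ge\exp\{-(1+o(1))\Lambda\}$.
\end{proposition}

\begin{proof}
Fix an outcome $j$ and a $k$-adversary for the veto protocol. At least $n-k$ parties are honest. Since corruption
precedes the message, the first $n-k$ honest messages are independent and uniform. If more than $n/q$ of them name
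$j$, then $j$ is not the outcome. Hence $1-V\ge P(A)$, where $P$ is the binomial law with parameters $n-k$ and
$p=1/q$, and $A=(n/q,\infty)$.

Fix $\eps>0$, and let $Q$ be the binomial law with parameters $n-k$ and $p'=(n+\eps k)/(q(n-k))$. Note that
$p'/p\to1$. The mean of $Q$ is $(n+\eps k)/q$ and its variance is $(1+o(1))n(q-1)/q^2$. Chebyshev's inequality gives
$Q(A^c)\le(1+o(1))/(2\eps^2\Lambda)\to0$. By Taylor's formula the relative entropy of $Q$ with respect to $P$
satisfies
$$D(Q\|P)\le\frac{(n-k)(p'-p)^2}{2\min_{x\in[p,p']}x(1-x)}=(1+o(1))(1+\eps)^2\Lambda.$$
The data processing inequality gives $Q(A)\log(1/P(A))\le D(Q\|P)+\log2$. As $\eps$ is arbitrary, the assertion
follows.
\end{proof}

\noindent{\bf The circle protocol.} Fix a rational $\eps\in(0,1/3)$, and put
$$\delta_t:=\frac{2}{k(1+\eps-t/n)},\quad t\in[n],\qquad\qquad d:=\max_t\delta_t=\frac2{\eps k}.$$
We assume that $k$ is so large that $d\le\eps$. A circle of length one is divided into $q$ equal arcs, one for each
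outcome. Party $t$ deletes an arc of length $\delta_t$ in a uniformly random position. The two loose ends are joined,
and the circle is dilated by the factor $1/(1-\delta_t)$. The part belonging to an outcome remains an arc, possibly
empty. After $n$ steps the outcome with the longest arc is selected, with ties going to the smallest.

To keep the protocol finite, party $t$ chooses the position uniformly from an equally spaced grid that contains the
endpoints of the current arcs and whose mesh divides $\delta_t$. Such a grid exists because all lengths are rational.

\begin{proposition}\label{prop:circle}
If $k^2/n\to\infty$, $k/n\to0$, $q\to\infty$ and $q\le2n$, then
$$V(n,k,q)\le(1+o(1))\big(1-e^{-k^2/(2nq)}\big).$$
\end{proposition}

Under honest play the length of a given arc behaves like a critical branching diffusion, and tends to die out. A
corrupted party can enlarge it by at most the factor $1/(1-\delta_t)$. The cumulative effect of the corruptions is
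measured by
$$B_t:=-\sum_{s\le t,\ s\text{ not honest}}\log(1-\delta_s),\qquad\text{where}\quad 0\le B_t\le2kd=4/\eps.$$
The proof of Proposition~\ref{prop:circle} rests on two auxiliary results. The first shows that, with our choice of
$\delta_t$, the diffusion runs for long enough however the adversary times its corruptions.

\begin{lemma}\label{lem:clock}
Let $c_\eps:=\exp\{-2-2\int_0^1\log(\eps+x)\,\mathrm dx\}$, so that $c_\eps\nearrow1$ as $\eps\searrow0$. If
$k\to\infty$ and $k/n\to0$, then, uniformly over all sets of at most $k$ corrupted parties,
$$\sum_{t\text{\rm\ honest}}\delta_t^2e^{-B_{t-1}}\ge(c_\eps-o(1))\frac{4n}{k^2}.$$
\end{lemma}

The second is a discrete form of the fact that the branching diffusion of Feller~(1951), started at $u_0$, survives
until time $S$ with probability $1-e^{-2u_0/S}$. It allows for a smaller variance near zero.

\begin{lemma}\label{lem:surv}
Fix $c>0$. Consider a sequence of non-negative processes $(u_t)_{t=0}^n$, adapted to filtrations $(\F_t)$, with
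deterministic $u_0>0$, and sequences of constants $d,S>0$, such that $d\to0$, $S\to\infty$ and $S^2u_0\to\infty$.
Let $\sigma_t\in[0,d]$ be $\F_{t-1}$-measurable. Suppose that $u_t\le u_{t-1}$ on $\{\sigma_t=0\}$, and that on
$\{\sigma_t>0\}$
\begin{equation}\label{dyn}
\EE[u_t|\F_{t-1}]=u_{t-1},\qquad u_t\le(1+2d)u_{t-1},\qquad
\Var(u_t|\F_{t-1})\ge\sigma_t\frac{u_{t-1}^2}{1+u_{t-1}}.
\end{equation}
Then
$$\PP\Big(u_n\ge cu_0,\ \sum_{t=1}^n\sigma_t\ge S\Big)\le(1+o(1))\big(1-e^{-2u_0/S}\big).$$
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:circle}]
Consider the circle protocol with $\eps$ fixed, and any sequence of outcomes $j$ and $k$-adversaries. Let $x_t$ be the
length of the arc of $j$ after step $t$. Let $\F_{t-1}$ contain everything that precedes the $t$th message, including
whether party $t$ is honest. We have $x_t=(x_{t-1}-\xi_t)/(1-\delta_t)$, where $\xi_t\ge0$ is the length that party
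$t$ cuts from the arc of $j$.

Suppose that party $t$ is honest, and write $x=x_{t-1}$ and $\delta=\delta_t$. Each cell of the grid is deleted with
probability $\delta$, so $\EE[\xi_t|\F_{t-1}]=\delta x$. Also $\PP(\xi_t>0|\F_{t-1})\le x+\delta$. The Cauchy-Schwarz
inequality gives $\EE[\xi_t^2|\F_{t-1}]\ge\delta^2x^2/(x+\delta)$, and hence
\begin{equation}\label{xvar}
\EE[x_t|\F_{t-1}]=x,\qquad \Var(x_t|\F_{t-1})\ge(1-x-\delta)\frac{\delta^2x^2}{x+\delta}.
\end{equation}
If party $t$ is not honest, then $x_te^{-B_t}\le x_{t-1}e^{-B_{t-1}}$. Thus $x_te^{-B_t}$ is a non-negative
supermartingale starting at $1/q$. For $T:=\inf\{t:x_t>\eps\}$ the maximal inequality yields
\begin{equation}\label{stop}
\PP(T\le n)\le e^{4/\eps}/(\eps q).
\end{equation}

Define $u_t:=x_{t\wedge T}e^{-B_{t\wedge T}}/d$. Let $\sigma_t:=(1-2\eps)\delta_t^2e^{-B_{t-1}}/d$ if party $t$ is
honest and $t\le T$, and let $\sigma_t:=0$ otherwise. Then $\sigma_t\le d$, and $u_t\le u_{t-1}$ on $\{\sigma_t=0\}$.
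On $\{\sigma_t>0\}$ we have
$$1-x-\delta\ge1-2\eps,\qquad x+\delta\le d\,e^{B_{t-1}}(1+u_{t-1}),\qquad (1-\delta)^{-1}\le1+2d,$$
so that \eqref{dyn} follows from \eqref{xvar}. We take
$$S:=(1-3\eps)c_\eps\frac{4n}{k^2d},\qquad\text{so that}\qquad
u_0=\frac1{qd},\qquad \frac{2u_0}S=\frac{1}{(1-3\eps)c_\eps}\,\frac{k^2}{2nq}.$$
Here $S$ is of order $n/k$ and $S^2u_0$ is of order $n^2/(kq)$, and both tend to infinity.

If $\out=j$, then $x_n\ge1/q$. If in addition $T>n$, then $u_n\ge e^{-4/\eps}u_0$, and for large $n$
Lemma~\ref{lem:clock} gives $\sum_t\sigma_t\ge S$. We now use Lemma~\ref{lem:surv}, \eqref{stop} and the inequality
\begin{equation}\label{conc}
1-e^{-\alpha y}\le\alpha(1-e^{-y}),\qquad \alpha\ge1,\ y\ge0,
\end{equation}
to conclude that
$$\PP(\out=j)\le\frac{1+o(1)}{(1-3\eps)c_\eps}\big(1-e^{-k^2/(2nq)}\big)+\frac{e^{4/\eps}}{\eps q}.$$
The last term is negligible compared with the first, because $q\to\infty$ and $k^2/n\to\infty$. Letting
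$\eps\searrow0$ completes the proof.
\end{proof}

\subsubsection*{Proofs of Lemmas~\ref{lem:clock} and \ref{lem:surv}}

\begin{proof}[Proof of Lemma~\ref{lem:clock}]
We have $(n-s)\delta_s\le2n/k$ and $-\log(1-\delta_s)\le\delta_s/(1-d)$. As at most $k$ parties are corrupted,
$$\frac1n\sum_{t=1}^nB_{t-1}=-\frac1n\sum_{s\text{ not honest}}(n-s)\log(1-\delta_s)\le\frac2{1-d}.$$
Moreover, $\frac1n\sum_{t=1}^n\log(1+\eps-t/n)\le\int_0^1\log(\eps+x)\,\mathrm dx$. The arithmetic-geometric mean
inequality therefore gives
$$\frac1n\sum_{t=1}^n\delta_t^2e^{-B_{t-1}}\ge
\frac4{k^2}\exp\Big\{-2\int_0^1\log(\eps+x)\,\mathrm dx-\frac2{1-d}\Big\}=(c_\eps-o(1))\frac4{k^2}.$$
The corrupted parties contribute at most $kd^2=4/(\eps^2k)=o(n/k^2)$ to the sum over $t$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:surv}]
We modify the classical exponential martingale of the branching diffusion by a square-root term. Fix
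$\eta\in(0,1/3)$ and $M>0$. The polynomial $(1-\eta)(1+y)(1+y^2)-y^3$ is bounded above on $[0,\infty)$. Taking
$y=\sqrt u$, we find a constant $C=C(\eta)\ge1$ such that
\begin{equation}\label{poly}
(1-\eta)(u+\sqrt u)\le\frac{u^2+C\sqrt u/4}{1+u},\qquad u\ge0.
\end{equation}
Let $\lambda:\mathbb R\to(0,\infty)$ be the solution of
\begin{equation}\label{ode}
\lambda'=\frac{(1-2\eta)\lambda^2}{2(1+2C\lambda)},\qquad \lambda(S)=\frac M{cu_0}.
\end{equation}
It exists globally, since $0<\lambda'\le\lambda$. We put
$$f(s,u):=\lambda(s)u+C\lambda(s)^2\sqrt u,\qquad \varphi:=1-e^{-f},\qquad s_t:=\sigma_1+\cdots+\sigma_t.$$

\noindent\textbf{Step 1:} We show that, for small $d$, the process $\varphi(s_t,u_t)$, stopped when
$f(s_t,u_t)\ge M$ for the first time, is a supermartingale. If $\sigma_t=0$ or $u_{t-1}=0$, the process does not
increase at step $t$. Otherwise write $s=s_{t-1}$, $u=u_{t-1}$, $\sigma=\sigma_t$, $\bar u=(1+2d)u$ and
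$\bar\lambda=\lambda(s+\sigma)$, and assume that $f_0:=f(s,u)<M$. By \eqref{ode} we have
$\partial_sf=\lambda'(u+2C\lambda\sqrt u)\le\frac12(1-2\eta)\lambda^2(u+\sqrt u)$, so that
\begin{equation}\label{up}
\varphi(s+\sigma,u)-\varphi(s,u)\le\tfrac12(1-2\eta)\,\sigma e^{-f_0}\bar\lambda^2(u+\sqrt u).
\end{equation}
The function $\psi:=-\partial_u^2\varphi=e^{-f}\big((\partial_uf)^2-\partial_u^2f\big)$ is positive and decreasing in
$u$. As $0\le u_t\le\bar u$, Taylor's formula and \eqref{dyn} give
\begin{equation}\label{down}
\EE[\varphi(s+\sigma,u_t)|\F_{t-1}]\le\varphi(s+\sigma,u)-\frac\sigma2\,\frac{u^2}{1+u}\,\psi(s+\sigma,\bar u).
\end{equation}
From $\bar\lambda\le e^d\lambda(s)$ and $\bar u\le e^{2d}u$ we get
$f(s+\sigma,\bar u)\le e^{4d}f_0\le f_0+(e^{4d}-1)M$. Hence
$$\psi(s+\sigma,\bar u)\ge\gamma\,e^{-f_0}\bar\lambda^2\Big(1+\frac C4u^{-3/2}\Big),\qquad
\gamma:=\exp\{-(e^{4d}-1)M-3d\}.$$
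By \eqref{poly} the term subtracted in \eqref{down} is at least
$\frac12\gamma(1-\eta)\sigma e^{-f_0}\bar\lambda^2(u+\sqrt u)$. This is at least the right-hand side of \eqref{up} once
$\gamma(1-\eta)\ge1-2\eta$, which holds for small $d$.

\noindent\textbf{Step 2:} On the event $E:=\{u_n\ge cu_0,\ s_n\ge S\}$ we have $f(s_n,u_n)\ge\lambda(S)cu_0=M$. By
Step~1 and optional stopping,
\begin{equation}\label{os}
\PP(E)\le\frac{1-e^{-f(0,u_0)}}{1-e^{-M}}.
\end{equation}
Integrating \eqref{ode} shows that $y:=1/\lambda(0)$ satisfies
$$y+2C\log y=\tfrac12(1-2\eta)S+1/\lambda(S)-2C\log\lambda(S).$$
Since $S^2u_0\to\infty$, eventually $\lambda(S)\le S^2$. As $S\to\infty$, it follows that eventually
$y\ge\frac12(1-3\eta)S$. Using $S^2u_0\to\infty$ once more, we obtain
$$f(0,u_0)=\frac{u_0}y\Big(1+\frac C{y\sqrt{u_0}}\Big)\le\frac{1+o(1)}{1-3\eta}\,\frac{2u_0}S.$$
We insert this in \eqref{os} and apply \eqref{conc}. The assertion follows on letting $\eta\searrow0$ and
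$M\to\infty$.
\end{proof}

\section{The optimal forcing probability}\label{sec:opt}
When there are more outcomes than parties, we first shorten the list of outcomes by random elimination, in the spirit
of the baton-passing protocol of Saks~(1989).

\begin{lemma}\label{lem:red}
Let $1\le l<n<q$ and $\beta:=(q/n)^{1/l}(1+1/n)$. Then
$$V(n,k,q)\le\frac nq\,\beta^k\,V(n-l,k,n).$$
\end{lemma}

\begin{proof}
Let $q_t:=\lceil n(q/n)^{1-t/l}\rceil$, so that $q_0=q$, $q_l=n$ and $1\le q_{t-1}/q_t\le\beta$. Starting from $[q]$,
party $t\le l$ retains a uniformly random subset of size $q_t$ of the current list. The other $n-l$ parties then run an
arbitrary protocol on the $n$ retained outcomes.

Let $I_t$ indicate that $j$ is on the list after step $t$. An honest step preserves the conditional mean of $I_t/q_t$,
and a corrupted step multiplies $I_t/q_t$ by at most $\beta$. If $K_t\le k$ is the number of corrupted steps up to $t$,
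then $\beta^{-K_t}I_t/q_t$ is a supermartingale. Hence $\PP(I_l=1)\le\beta^kn/q$. Conditionally on the first $l$ steps
the adversary is a $k$-adversary for the second protocol, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We have to show that $-\log(1-V)\sim\Lambda$. Note that \eqref{range} implies $k/n\to0$.

\noindent\textbf{Lower bound.} Fix $\eps\in(0,1)$ and apply Theorem~\ref{thm:attack} with $H=(1-\eps)^2\Lambda$. For
large $n$ we have $m\le(1-\eps)k+k^2/n\le(1-\eps/2)k$. Hence $1-V\le e^{-H}+e^{-\eps^2k/8}$, and
$$-\log(1-V)\ge H-\exp\{H-\eps^2k/8\}.$$
Here $H\le k^2/n=o(k)$. By \eqref{range} we also have $\log q\le\log n+o(n/k)=o(k)$, and $\Lambda\ge1/q$ for large $n$.
The last term in the display is therefore $o(1/q)=o(\Lambda)$. As $\eps$ is arbitrary,
$-\log(1-V)\ge(1-o(1))\Lambda$.

\noindent\textbf{Upper bound.} By passing to subsequences it suffices to treat three cases. If $\Lambda\to\infty$, the
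bound is Proposition~\ref{prop:veto}.

If $\Lambda$ is bounded and $q\le n$, then $q\to\infty$, and Proposition~\ref{prop:circle} gives
$V\le(1+o(1))(1-e^{-\Lambda})$. Thus $1-V\ge e^{-\Lambda}(1-o(\Lambda))$, as required.

Finally, let $q>n$, in which case $\Lambda\to0$. We apply Lemma~\ref{lem:red} with
$l=\lceil(nk\log(2+q/n))^{1/2}\rceil$. By \eqref{range} we have $l/n\to0$ and $\beta^k\to1$.
Proposition~\ref{prop:circle} then yields
$$V\le(1+o(1))\,\frac nq\,\frac{k^2}{2(n-l)n}=(1+o(1))\Lambda,$$
and so $-\log(1-V)\le(1+o(1))\Lambda$. In all the protocols used, each party speaks once.
\end{proof}

We next record bounds that hold without the condition \eqref{range}. They agree up to a constant factor whenever
$k\log(2+q/n)=O(n)$, and in particular whenever $q\le n$.

\begin{theorem}\label{thm:all}
There are absolute constants $c,C>0$ such that, for all $n,q\ge2$ and $0\le k\le n$,
$$c\,\min\Big\{1,\frac{1+k^2/n}q\Big\}\le V(n,k,q)\le C\,\frac{1+k^2/n}q\,\max\Big\{1,\frac qn\Big\}^{3k/n}.$$
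\end{theorem}

\begin{proof}
As $V\ge1/q$, for the lower bound we may assume that $k^2\ge32n$, and hence that $k\ge32$. Let
$q':=\min\{q,\lfloor k^2/(16n)\rfloor\}\ge2$, and divide the outcomes of a given protocol into $q'$ blocks of size at
most $2q/q'$. We apply Theorem~\ref{thm:attack} with $H=1$ to the protocol that outputs the block. Since
$m\le k/\sqrt8+k/16\le k/2$, some block can be forced with probability at least $1-e^{-1}-e^{-k/8}>1/2$. One of its
elements then has probability at least $q'/(4q)$, which gives the lower bound.

For the upper bound assume first that $q\le2n$, and allow any $k\ge0$. There is $c_0\in(0,1)$ such that
$V\le2\Lambda\le2k^2/(nq)$ whenever $\sqrt n/c_0\le k\le c_0n$. Indeed, counterexamples with $c_0\to0$ would satisfy
\eqref{range} and contradict Theorem~\ref{main}. If $k>c_0n$, then $k^2/(nq)\ge c_0^2/2$. Hence
$V\le2c_0^{-2}k^2/(nq)$ for all $k\ge\sqrt n/c_0$. As $V$ is non-decreasing in $k$, it follows that
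$V\le C(1+k^2/n)/q$ for all $k\ge0$.

For $q>2n$ we apply this bound to $V(n-l,k,n)$ with $l=\lfloor n/2\rfloor\ge n/3$, and use Lemma~\ref{lem:red}, noting
that $\beta^k\le e\,(q/n)^{3k/n}$.
\end{proof}

\begin{example}
{\bf (i)} (The threshold.) Let $q\to\infty$, $q=o(n)$ and $k\sim x\sqrt{nq}$ with $x>0$ fixed. Then
$V\to1-e^{-x^2/2}$, so the limiting profile of the threshold is the Rayleigh distribution function.

\noindent{\bf (ii)} (Lotteries.) Let $q=n$ and $\sqrt n\ll k\ll n$. In the best lottery among the $n$ parties, the
adversary can make a party named in advance win with probability $(1+o(1))k^2/(2n^2)$, and no more. By comparison, if
the candidates are eliminated one at a time by different parties, then corrupting the last $k$ of these parties gives
probability $(k+1)/n$.

\noindent{\bf (iii)} (Random strings.) Let $q=2^\ell$, with $1\ll k^2/n\ll2^\ell$ and $k\ell\ll n$. The best min-entropy
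that can be guaranteed for an $\ell$-bit string is
$$\ell-\log_2\frac{k^2}{2n}+o(1).$$
In this range no protocol produces even one bit that the adversary cannot force, by Theorem~\ref{thm:attack}.
Nevertheless, the parties can produce a string that lacks only $O(\log n)$ bits of min-entropy.
\end{example}

\end{document}
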